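\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}\newcommand{\FF}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\inv}{\mathrm{inv}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bfG}{\mathbf G}\newcommand{\bfB}{\mathbf B}
\newcommand{\calo}{\mathcal O}\newcommand{\call}{\mathcal L}\newcommand{\calk}{\mathcal K}
\newcommand{\calf}{\mathcal F}\newcommand{\frkX}{\mathfrak X}
\newcommand{\frkp}{\mathfrak p}\newcommand{\frkl}{\mathfrak l}
\newcommand{\Vb}{\overline V}\newcommand{\wh}{\widehat}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
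\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\begin{document}

\title{Non-vanishing of $p$-adic $L$-functions for $\U(3)\times\U(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a stable pair of automorphic representations of the definite unitary groups $\U(3)$ and $\U(2)$ that is locally distinguished and has generic weights. We prove that, for all ordinary primes $p$ outside a set of density zero, only finitely many of its central values vanish along the anticyclotomic $\ZZ_p$-extension. Hence the five-variable $p$-adic $L$-function of Hsieh and Yamana through the pair is not zero. For $\U(n+1)\times\U(n)$ with two critical infinity types, we show that one non-zero central value gives non-vanishing on a group of tame branches of bounded index, at every ordinary prime.
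\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves a non-vanishing theorem of Cornut--Vatsal type for the $L$-series of $\U(3)\times\U(2)$. Hsieh and Yamana \cite{HY} attached a five-variable $p$-adic $L$-function to a pair of Hida families on these groups. All the values that it interpolates are central, so the construction leaves open whether the function is zero. We answer this question for the families through a given pair of generic weight, for almost all $p$.

\subsection{Anticyclotomic twists}

Let $E\subset\CC$ be an imaginary quadratic field of class number $h_E$. Let $G=\U(n+1)$ and $H=\U(n)$ be the unitary groups of a positive definite Hermitian space over $E$ and of a hyperplane in it. Fix irreducible automorphic representations $\pi$ of $G(\A)$ and $\sigma$ of $H(\A)$ such that
\begin{gather}
\text{the base changes $\BC(\pi)$ and $\BC(\sigma)$ are cuspidal;}\tag{cusp}\\
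\Hom_{H(\QQ_v)}(\pi_v\otimes\sigma_v,\CC)\neq0\text{ for every place $v$.}\tag{dist}
\end{gather}
Let $\lambda_1>\dots>\lambda_{n+1}$ and $\mu_1>\dots>\mu_n$ be the Harish-Chandra parameters of $\pi_\infty$ and $\sigma_\infty$. We call
\[\kappa_{ik}=\lambda_i+\mu_k\in\tfrac12+\ZZ\]
the \emph{exponents} of the pair. At the real place (dist) is the interlacing relation $\lambda_1>-\mu_n>\lambda_2>\dots>-\mu_1>\lambda_{n+1}$, so half of the exponents are positive.

An automorphic character $\chi$ of $\U(1)$ has \emph{type $j$} if $\chi_\infty(z)=z^j$. It is \emph{unramified} at $q$ if it is trivial on the maximal compact subgroup of $\U(1)(\QQ_q)$, which is the whole group unless $q$ splits in $E$. Put
\[L(\chi)=L\Bigl(\frac12,\BC(\pi)\times\BC(\sigma\otimes\chi\circ\det)\Bigr).\]
For a split prime $p$ let $\frkX_p$ be the group of characters of type $0$ that are unramified outside $p$. Through $x\mapsto x/x^c$ they are ring class characters of $p$-power conductor. If $p\nmid 6h_E$, those of $p$-power order are the finite order characters of the anticyclotomic $\ZZ_p$-extension of $E$.

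We call a split prime $p\nmid6h_E$ \emph{ordinary} if $\pi_p$ and $\sigma_p$ are unramified and, for some $\iota_p:\CC\simeq\CC_p$, their Satake parameters have valuations $-\lambda_i$ and $-\mu_k$ (cf.\ \cite[Definition 2.3]{HY}).

Fix a number field $K\supset E$ such that $\Aut(\CC/K)$ fixes the isomorphism classes of the finite parts of $\pi$ and $\sigma$. Let $w_K$ and $w_E$ be the numbers of roots of unity in $K$ and $E$. Put
\[M=h_Ew_K/w_E,\qquad \frkX_p^M=\{\chi^M\mid\chi\in\frkX_p\}.\]
For ordinary $p$ the group $\frkX_p^M$ contains every character of $p$-power order, and its index in $\frkX_p$ is bounded independently of $p$.

\subsection{The non-vanishing theorem}

\begin{theorem}\label{thm:A}
Let $n=2$ and assume \textup{(cusp)} and \textup{(dist)}. Suppose that
\begin{enumerate}
\item[(a)] the six exponents are distinct and different from $\pm\frac12$;
\item[(b)] their sum is not zero, or all of them satisfy $|\kappa_{ik}|>h_Ew_K+1$.
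\end{enumerate}
Then for every ordinary prime $p$ outside a set of Dirichlet density zero,
\[L(\chi)\neq0\quad\text{for all but finitely many }\chi\in\frkX_p^M.\]
In particular, only finitely many central values vanish along the anticyclotomic $\ZZ_p$-extension of $E$.
\end{theorem}

\begin{corollary}\label{cor:A}
Let $\pi$, $\sigma$ and $p$ be as in Theorem \ref{thm:A}, and let $\chi_0\in\frkX_p^M$. Let $\boldsymbol f$ and $\boldsymbol g$ be Hida families as in \cite[Theorem 1.1]{HY} passing through $\pi$ and $\sigma\otimes\chi_0\circ\det$. Then their five-variable $p$-adic $L$-function $L_p(\mathbf V)$ is not zero.
\end{corollary}

One half of the proof works in every rank and at every ordinary prime.

\begin{theorem}\label{thm:B}
Let $n\geq1$. Assume \textup{(cusp)} and \textup{(dist)}, and that $\frac12$ and $-\frac12$ are not both exponents. Let $p$ be an ordinary prime. If $L(\chi)\neq0$ for one $\chi\in\frkX_p^M$, then $L(\chi)\neq0$ for all but finitely many $\chi\in\frkX_p^M$.
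\end{theorem}

For example, if $M=1$ and $L(\frac12,\pi\times\sigma)\neq0$, then at every ordinary prime only finitely many characters in the whole group $\frkX_p$ have $L(\chi)=0$. The Weierstrass preparation theorem alone gives this only for the characters of $p$-power order.

\begin{remark}
\begin{enumerate}
\item For $n=1$ non-vanishing of this kind is the definite case of Mazur's conjecture. It was proved by Vatsal \cite{Vat} and Cornut--Vatsal \cite{CV}, and extended to higher weight by Chida--Hsieh \cite{CH}. Their method applies Ratner's theorem to a bounded number of CM points. For $n\geq2$ these points are replaced by orbits of $\mathrm{SU}(n)$ of growing volume.
\item Yifeng Liu \cite{Liu1} conjectured the non-vanishing for all $n$, in trivial weight. Non-vanishing in Hida families is a hypothesis of his divisibility in the main conjecture \cite{Liu2}. We know of no earlier result for $n\geq2$ under (cusp) that does not assume a non-zero central value. In Theorem \ref{thm:A} the series $L(s,\pi\times\sigma)$ may vanish at the centre to any even order, and no hypothesis is made on residual representations.
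\item The cyclotomic non-vanishing theorems of \cite{Jan,DJR} also use congruences between two critical types. There the second type gives a non-central value, which is known to be non-zero. No such value exists in an anticyclotomic family.
\item We do not prove the full conjecture. Theorem \ref{thm:A} omits a set of primes of density zero, and (a) excludes trivial weight. Almost all split primes are expected to be ordinary for a typical pair, but this is not known in the weights considered here.
\end{enumerate}
\end{remark}

\subsection{The method}

The proof of Theorem \ref{thm:A} has two steps.
\begin{itemize}
\item[(i)] We prove Theorem \ref{thm:B} in Sections \ref{sec:2} and \ref{sec:3}. The $p$-adic measure ties the characters of type $0$ in a branch to those of type $\pm1$. Galois conjugation preserves the vanishing of central values, but it permutes the branches differently for the two types. Comparing the two actions moves the vanishing from one branch to the others.
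\item[(ii)] For almost all $p$ we find a character $\chi$ of conductor $p$ and of prime order $\ell\mid p-1$ with $L(\chi)\neq0$. Section \ref{sec:4} shows that the $\ell$-adic Selmer group of the twist vanishes for all but a proportion $O(1/\ell)$ of the split primes $p\equiv1\pmod\ell$, subject to a parity condition. In Section \ref{sec:5} a theorem of Skinner and Urban \cite{SU} gives both the parity and the non-vanishing.
\end{itemize}
The use of Galois conjugation in such problems goes back to Rohrlich \cite{Roh}. The pairing in step (ii) is a residual form of the tame height of Mazur and Tate \cite{MT}. Controlling the Selmer groups of twists by Frobenius elements follows Mazur--Rubin \cite{MR2} and Smith \cite{Smi}. The restriction to $n=2$ lets us use the Kim--Shahidi lift to $\GL_6$.

\section*{Notation}

We write $\A$ and $\wh\QQ$ for the rings of ad\`eles and finite ad\`eles of $\QQ$. The finite part of a character or representation carries the subscript $\mathbf f$. An isomorphism $\iota_p$ determines a prime $\frkp$ of $E$. For split $p$ we use $\frkp$ to identify unitary groups over $\QQ_p$ with general linear groups, and we often suppress $\iota_p$.

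The absolute Galois group of a field $F$ is $\Gamma_F$. Complex conjugation is $c$, and $g^c=cgc$. If $V$ is a $\Gamma_E$-module, then $V^c$ is the same space with $g$ acting as $g^c$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. All cochains are continuous. We use the endoscopic classification for unitary groups \cite{Mok,KMSW}.

\section{The anticyclotomic measure}\label{sec:2}

Measures of this kind are constructed in \cite{HY,Liu1,Liu2}. We give a short construction that covers all ranks, weights and branches.

\subsection{Period integrals}

Put $\bfG=G\times H$ and $\varPi=\pi\otimes\sigma$, and embed $H$ diagonally in $\bfG$. By (cusp) and \cite{Car}, $\varPi$ is tempered. Write $\varPi_\infty=\call(\CC)$, where $\call$ is an algebraic representation of $\bfG_E=\GL_{n+1}\times\GL_n$. We realize $\varPi_{\mathbf f}$ in the space of smooth functions
\[F:\bfG(\wh\QQ)\to\call^\vee(\CC),\qquad F(\gamma g)=\gamma F(g)\quad(\gamma\in\bfG(\QQ)),\]
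in such a way that it is spanned by functions with values in $\call^\vee(\overline\QQ)$.

An integer $j$ is \emph{critical} if each $\kappa_{ik}+j$ has the sign of $\kappa_{ik}$. By the branching law, $\call$ then contains a non-zero vector $u_j$, unique up to a scalar, with $hu_j=(\det h)^{-j}u_j$ for $h\in H$. A character is critical if its type is critical. For such a character put
\[\mathscr P_\chi(F)=\int_{H(\QQ)\backslash H(\wh\QQ)}\langle u_j,F(h)\rangle\chi_{\mathbf f}(\det h)\,dh.\]
We give the quotient volume one, so this is a finite sum with rational weights. For a vector $F_q$ in the unitary representation $\varPi_q$ put
\[I_q(F_q,\chi_q)=\int_{H(\QQ_q)}(hF_q,F_q)\chi_q(\det h)\,dh.\]

\begin{theorem}[\cite{BLZZ,BP2}]\label{thm:II}
If $F=\otimes_qF_q$, then $|\mathscr P_\chi(F)|^2$ is a non-zero multiple of $L(\chi)\prod_qI_q(F_q,\chi_q)$, where $q$ runs over any sufficiently large finite set of primes. The form $I_q(\,\cdot\,,\chi_q)$ is non-zero if and only if $\varPi_q\otimes\chi_q\circ\det$ has a non-zero $H(\QQ_q)$-invariant functional.
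\end{theorem}

For $\tau\in\Aut(\CC/E)$ let $\chi^\tau$ be the character of the same type as $\chi$ with finite part $\tau\circ\chi_{\mathbf f}$.

\begin{lemma}\label{lem:galois}
Let $\chi$ be critical and unramified at all non-split primes. Then every $I_q(\,\cdot\,,\chi_q)$ is non-zero. If $L(\chi)=0$, then $L(\chi^\tau)=0$ for all $\tau\in\Aut(\CC/K)$.
\end{lemma}

\begin{proof}
The invariant functional exists by (dist) at non-split primes, and is the Rankin--Selberg integral at split primes. So $L(\chi)=0$ if and only if $\mathscr P_\chi$ vanishes on $\varPi_{\mathbf f}$. Taking $u_j$ rational over $E$, we have $\tau(\mathscr P_\chi(F))=\mathscr P_{\chi^\tau}(\tau\circ F)$. The functions $\tau\circ F$ again form a realization of $\varPi_{\mathbf f}$.
\end{proof}

\subsection{The open orbit}

Until the end of Section \ref{sec:3} the prime $p$ is ordinary. Choose a Borel subgroup $\bfB$ of $\bfG$ over $\QQ_p$ such that $\bfB\cap H=1$ and $\bfB H$ is open. In this subsection we identify groups with their $\QQ_p$-points.

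Realize $\call(\CC_p)$ as the polynomial functions on $\bfG$ that transform on the left by an algebraic character $\delta_{\rm alg}$ of $\bfB$. Realize $\varPi_p$ as the smooth functions that transform by an unramified character $\delta_{\rm sm}$. Since $\varPi_p$ is an irreducible principal series, we may order its Satake parameters as we like. Ordinarity means that for one ordering $\delta_{\rm alg}\delta_{\rm sm}$ takes values in the $p$-adic units, and we fix this ordering.

Multiplication of functions identifies $\varPi_p\otimes\call(\CC_p)$ with a space $\mathcal I$ of functions on $\bfG$. For $\Phi\in\mathcal I$ the absolute value $|\Phi|_p$ is left $\bfB$-invariant. Hence $\|\Phi\|=\sup|\Phi|_p$ is a $\bfG$-invariant norm.

Fix a vector $F^p\in\otimes_{q\neq p}\varPi_q$. For $\Phi=\phi\otimes u$ put
\[\wh\Phi(g)=\langle g_pu,(\phi\otimes F^p)(g)\rangle,\]
and extend linearly. This is a continuous $\CC_p$-valued function on the compact space $\bfG(\QQ)\backslash\bfG(\wh\QQ)$, and $\Phi\mapsto\wh\Phi$ commutes with right translation at $p$.

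\begin{lemma}\label{lem:norm}
There is a constant $C$ such that $\sup|\wh\Phi|_p\leq C\|\Phi\|$ for all $\Phi\in\mathcal I$.
\end{lemma}

\begin{proof}
Let $N$ be the unipotent radical of a Borel subgroup opposite to $\bfB$. Choose an open compact subgroup $N_0\subset N$ and an element $t$ of the common torus such that the groups $N_m=t^mN_0t^{-m}$ shrink to $1$. Let $\phi_m\in\varPi_p$ be supported on $\bfB N_m$ and equal to $1$ on $N_m$.

The inequality holds for some $C$ on the finite dimensional space $\phi_0\otimes\call$. It holds with the same $C$ on every translate of this space, and $\phi_m\otimes\call$ is such a translate. Partition $\bfB\backslash\bfG$ into open compact sets, each contained in a translate of the big cell. For large $m$ each of them is a disjoint union of translates of $\bfB N_m$. Thus any $\Phi$ is a sum of functions with disjoint supports, each lying in a translate of $\phi_m\otimes\call$. The ultrametric inequality finishes the proof.
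\end{proof}

Since $\bfB H$ is dense, we can normalize $u_j$ by $u_j(1)=1$, so that $u_j(h)=(\det h)^{-j}$ on $H$. Put $\calk_p=\GL_n(\ZZ_p)\subset H$. Let $\phi_\chi\in\varPi_p$ be the function supported on $\bfB\calk_p$ with $\phi_\chi(k)=\chi_p(\det k)^{-1}$ for $k\in\calk_p$.

\begin{lemma}\label{lem:test}
Let $\chi$ be critical and unramified outside $p$. Then $L(\chi)=0$ if and only if $\mathscr P_\chi(\phi_\chi\otimes F^p)=0$ for all $F^p$.
\end{lemma}

\begin{proof}
On functions supported in the open orbit, the inner product of the unitary principal series $\varPi_p$ is $\int_H\phi\overline{\phi'}\,dh$, up to a constant. Hence $I_p(\phi_\chi,\chi_p)$ is a non-zero multiple of
\[\Bigl|\int_H\phi_\chi(h)\chi_p(\det h)\,dh\Bigr|^2=\mathrm{vol}(\calk_p)^2.\]
Now apply Theorem \ref{thm:II} and Lemma \ref{lem:galois}.
\end{proof}

\subsection{Branches}

Let $\mathcal U^p$ be the maximal compact subgroup of the finite ad\`elic points of $\U(1)$ away from $p$. Put $\mathcal C_p=\U(1)(\QQ)\backslash\U(1)(\wh\QQ)/\mathcal U^p$. Its subgroup $\ZZ_p^\times/\mu(E)$ has index dividing $h_E$. Therefore
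\[\mathcal C_p=\Delta\times(1+p\ZZ_p),\]
where $\Delta$ is finite of order prime to $p$ and contains $\mu_{p-1}/\mu(E)$ with index dividing $h_E$. A character $\chi$ of type $j$ that is unramified outside $p$ has the $p$-adic avatar $\wh\chi(x)=\chi_{\mathbf f}(x)x_p^j$ on $\mathcal C_p$. The \emph{branch} of $\chi$ is $\wh\chi|_\Delta\in\wh\Delta$.

\begin{definition}
A branch is \emph{null} if $L(\chi)=0$ for every critical $\chi$ in it.
\end{definition}

\begin{proposition}\label{prop:rigid}
A branch that contains infinitely many critical characters with $L(\chi)=0$ is null.
\end{proposition}

\begin{proof}
Let $\phi^\circ\in\varPi_p$ be the spherical vector with $\phi^\circ(1)=1$. Fix $F^p$ such that $\phi^\circ\otimes F^p$ takes algebraic values; such vectors span $\otimes_{q\neq p}\varPi_q$. Let $\calk^p$ be an open compact subgroup of the points of $H$ away from $p$ that fixes $F^p$. Let $x_i$ represent the double cosets in $H(\QQ)\backslash H(\wh\QQ)/\calk_p\calk^p$, and let $m_i\in\QQ$ be their volumes.

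Let $\Psi$ be a linear combination of avatars of critical characters. Let $\Psi_i$ be the element of $\mathcal I$ supported on $\bfB\calk_p$ with $\Psi_i(k)=\Psi(\det x_ik^{-1})$ for $k\in\calk_p$. It exists because for $\Psi=\wh\chi$ it is $\wh\chi(\det x_i)\,\phi_\chi\otimes u_j$. Put
\[\Theta(\Psi)=\sum_im_i\wh{\Psi_i}(x_i).\]
The integrand of $\mathscr P_\chi(\phi_\chi\otimes F^p)$ is right $\calk_p\calk^p$-invariant, so
\[\Theta(\wh\chi)=\mathscr P_\chi(\phi_\chi\otimes F^p).\]

By Lemma \ref{lem:norm} the functional $\Theta$ is bounded for the supremum norm. Its domain contains the locally constant functions, so it is a measure on $\mathcal C_p$. Its values on open compact sets lie in one finite extension of $\QQ_p$. Indeed, $\phi^\circ$ generates the model of $\varPi_p$ over the number field generated by the values of $\delta_{\rm sm}$.

By the Weierstrass preparation theorem, $\Theta$ vanishes identically on any branch where it has infinitely many zeros. This holds for every $F^p$ as above, and Lemma \ref{lem:test} completes the proof.
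\end{proof}

\section{Galois conjugation of branches}\label{sec:3}

\subsection{Two actions on the set of branches}

\begin{proposition}\label{prop:branch}
Suppose that $\frac12$ and $-\frac12$ are not both exponents. Then the set of null branches is stable under multiplication by $\wh\Delta^M$.
\end{proposition}

\begin{proof}
One of $j=1$ and $j=-1$ is critical. Let $\omega$ be the Teichm\"uller character. The character $(z,x)\mapsto z^j\omega(x_p)^{-j}$ of $\U(1)(\RR)\times\ZZ_p^\times\mathcal U^p$ is trivial on $\mu(E)$, so it extends to an automorphic character $\xi$. After multiplying by a character of $\Delta$, we may assume that $\xi$ lies in the trivial branch. Then
\begin{equation}\label{eq:xi}
\xi_{\mathbf f}(x)=\iota_p^{-1}(x)^{-j}\qquad(x\in\mu_{p-1}).
\end{equation}
For $\tau\in\Aut(\CC/K)$ put $e_\tau=\xi^\tau\xi^{-1}\in\frkX_p$.

Let $\mathcal N\subset\frkX_p$ be the set of characters whose branch is null, and let $\chi\in\mathcal N$. Then $L(\chi\nu)=L(\xi\chi\nu)=0$ for every $\nu\in\frkX_p$ of $p$-power order. Since $\tau$ permutes these $\nu$, Lemma \ref{lem:galois} gives
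\[L(\chi^\tau\nu)=L(\xi e_\tau\chi^\tau\nu)=0\]
for all of them. By Proposition \ref{prop:rigid} both $\chi^\tau$ and $e_\tau\chi^\tau$ lie in $\mathcal N$. The first fact gives $\mathcal N^\tau=\mathcal N$, and the second then gives $e_\tau\mathcal N\subset\mathcal N$.

As $\frkX_p$ is a torsion group, $\mathcal N$ is stable under the subgroup $A$ generated by the $e_\tau$ and the characters of $p$-power order. The annihilator $A^\perp$ is a subgroup of $\Delta$. If $x\in\mu_{p-1}$ maps into $A^\perp$, then $\xi_{\mathbf f}(x)\in K$, and so $x^{w_K}=1$ by \eqref{eq:xi}. Hence the order of $A^\perp$ divides $h_Ew_K/w_E=M$. It follows that $A\supset\frkX_p^M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

The group $\frkX_p^M$ consists of the characters in $\frkX_p$ whose branch lies in $\wh\Delta^M$. One of these branches is not null by hypothesis, so none is null by Proposition \ref{prop:branch}. By Proposition \ref{prop:rigid} each of them contains only finitely many zeros. \qed

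\section{Selmer groups of tame twists}\label{sec:4}

From now on $n=2$. Until the end of \S\ref{ssec:sieve} we assume condition (a) of Theorem \ref{thm:A} and that
\[s=\sum_{i,k}\kappa_{ik}\neq0.\]

\subsection{The Galois representation}

By Kim and Shahidi \cite{KS} the functorial product $\Sigma=\BC(\pi)\boxtimes\BC(\sigma)$ exists on $\GL_6$ over $E$ as an isobaric sum of unitary cuspidal representations. Let $\ell$ be a split prime and fix $\iota_\ell$. Let $V$ be the Tate twist of $\rho_\pi\otimes\rho_\sigma$ with $L(V,z)=L(z+\frac12,\Sigma)$. It is pure of weight $-1$ at every finite place \cite{Car,Car2}. We label the primes above $\ell$ so that its Hodge--Tate weights are $\frac12+\kappa_{ik}$ at $\frkl$ and $\frac12-\kappa_{ik}$ at $\bar\frkl$.

\begin{lemma}
The representation $V$ is absolutely irreducible, and $\Sigma$ is cuspidal.
\end{lemma}

\begin{proof}
Both $\rho_\pi$ and $\rho_\sigma$ are absolutely irreducible \cite{BR,Rib}. If $V$ is not, then $\ad^0\rho_\pi$ and $\ad^0\rho_\sigma$ have a common irreducible constituent $R$. Since the exponents are distinct, $\mu_1-\mu_2$ is not of the form $\lambda_i-\lambda_{i'}$. So $R$ has only the Hodge--Tate weight $0$, and is a non-trivial character. Both $\rho_\pi$ and $\rho_\sigma$ are isomorphic to their twists by $R$. Taking determinants gives $R^3=R^2=1$, a contradiction.

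The cuspidal summands of $\Sigma$ have disjoint sets of exponents, so each is conjugate self-dual. Each is regular algebraic up to a twist, and $V$ is the sum of their Galois representations. Hence there is only one summand.
\end{proof}

\begin{definition}\label{def:aux}
An ordinary prime $\ell$, with an $\iota_\ell$ for which it is ordinary, is \emph{auxiliary} if the following hold:
\begin{enumerate}
\item $V$ comes from a $\Gamma_E$-lattice $T$ over a finite unramified extension $\calo$ of $\ZZ_\ell$, and $\FF=\calo/\ell$ is generated by the traces of $\Vb=T/\ell T$;
\item $\Vb$ is absolutely irreducible on $\Gamma_{E(\mu_\ell)}$.
\end{enumerate}
\end{definition}

Condition (2) holds outside a set of Dirichlet density zero by \cite[Proposition 5.3.2]{BLGGT}. The Frobenius traces generate a number field, and finitely many of them generate an order in it after inverting finitely many primes. So for large $\ell$ condition (1) follows from (2) and Carayol's theorem \cite{Cry}. Thus \emph{all ordinary primes outside a set of Dirichlet density zero are auxiliary}.

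In what follows $\ell$ is a sufficiently large auxiliary prime. Implied constants depend only on $\pi$ and $\sigma$. By the sign theorem \cite{BC} and the irreducibility of $\Vb$, there is a perfect \emph{symmetric} pairing on $T$ such that
\begin{equation}\label{eq:pol}
(gx,g^cy)=\varepsilon(g)(x,y)\qquad(g\in\Gamma_E).
\end{equation}
It identifies $\Vb^c$ with $\Vb^\vee(1)$. It also gives $\mathrm{Ind}_{\Gamma_E}^{\Gamma_\QQ}\Vb$ a perfect alternating pairing with values in $\FF(1)$.

\subsection{The residual image}

Let $E_1$ be the field cut out by the action of $\Gamma_E$ on $\Vb$ and $\mu_\ell$. It is Galois over $\QQ$ by \eqref{eq:pol}.

\begin{lemma}\label{lem:image}
\begin{enumerate}
\item The proportion of elements of $\Gamma_{E(\mu_\ell)}$ having the eigenvalue $1$ on $\Vb$ is $O(1/\ell)$.
\item The restriction $H^1(E,\Vb)\to H^1(E_1,\Vb)$ is injective.
\item $\Vb$ and $\Vb^c$ are non-isomorphic simple $\FF_\ell[\Gamma_E]$-modules, each with endomorphism ring $\FF$.
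\end{enumerate}
\end{lemma}

\begin{proof}
The character $\det\Vb$ is $\bar\varepsilon^{3+s}$ on inertia at $\frkl$ and $\bar\varepsilon^{3-s}$ on inertia at $\bar\frkl$. Let $P$ be the image of $\Gamma_{E(\mu_\ell)}$ in $\GL(\Vb)$. Take the quotient of two elements, one in each inertia group, on which $\bar\varepsilon$ has the same value $a$. This shows that $a^{2s}\in\det P$ for every $a\in\FF_\ell^\times$. Hence $\#\det P\geq(\ell-1)/2|s|$.

By Larsen and Pink \cite[Theorem 0.2]{LP} there are normal subgroups $P_3\subset P_2\subset P_1$ of $P$ with the following properties: $[P:P_1]$ is at most an absolute constant $J$, the group $P_1/P_2$ is a product of simple groups of Lie type, $P_2/P_3$ is abelian of order prime to $\ell$, and $P_3$ is an $\ell$-group. Irreducibility gives $P_3=1$. As $P_1/P_2$ is perfect, $\det P_2=\det P_1$.

The centralizer $P'$ of $P_2$ in $P$ has index $m\leq6!$. For $t\in P_2$ the element $\prod_{g\in P/P'}gtg^{-1}$ is central, hence scalar, and has determinant $(\det t)^m$. So $P$ contains at least $(\ell-1)/(2|s|\cdot6!\,J)$ scalars. In each coset of the scalars at most six elements have the eigenvalue $1$, which proves (1). A non-trivial scalar in $P$ is central in $\Gal(E_1/E)$, so $H^1(\Gal(E_1/E),\Vb)=0$. This proves (2).

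By Definition \ref{def:aux} the algebra $\FF_\ell[\Gamma_E]$ maps onto $\mathrm{End}_\FF\Vb$. An isomorphism $\Vb\simeq\Vb^c$ would therefore be semilinear over $\FF$. Determinants on inertia at $\frkl$ would then give $\bar\varepsilon^{2s}=1$, which is false for large $\ell$.
\end{proof}

\subsection{Local conditions}

Let $S$ be the set of places of $E$ above $\ell$, above the primes ramified in $E$, and above the primes where $\Sigma$ is ramified. Let $\Gamma_{E,S}=\Gal(E_S/E)$, where $E_S$ is the maximal extension unramified outside $S$. Put $\calo'=\calo[\zeta]$ and $\varpi=\zeta-1$, where $\zeta$ is a primitive $\ell$th root of unity.

We denote an automorphic character of $\U(1)$ and the corresponding $\ell$-adic character of $\Gamma_E$ by the same letter. Call such a character $\psi$ \emph{admissible} if the automorphic character is unramified at all primes below $S$ and the Galois character takes values in $1+\varpi\calo'$. Put $T_\psi=T\otimes\calo'(\psi)$ and $V_\psi=T_\psi[1/\ell]$, so that $T_\psi/\varpi=\Vb$.

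For $v\in S$ let $H^1_f(E_v,T_\psi)$ be the inverse image of the Bloch--Kato subspace $H^1_f(E_v,V_\psi)$. It is saturated and contains the torsion. Let $\calf_v(\psi)$ be its image in $H^1(E_v,\Vb)$. Put
\[\Sel(\psi)=\{a\in H^1(\Gamma_{E,S},\Vb)\mid a_v\in\calf_v(\psi)\text{ for all }v\in S\}.\]
This space depends only on the restrictions of $\psi$ to the places in $S$.

For a cocycle $b$ with values in $\Vb$ put $b^c(g)=b(g^c)$; this is a cocycle with values in $\Vb^c$. Since $T_\psi^c\simeq T_\psi^\vee(1)$, local duality \cite[Proposition 3.8]{BK} shows that
\begin{equation}\label{eq:orth}
\calf_v(\psi)\text{ and }\calf_{\bar v}(\psi)^c\text{ are exact annihilators under the cup product.}
\end{equation}

\begin{lemma}\label{lem:parity}
Let $\psi$ be admissible of type $j$, and let $r$ be the number of exponents with $\kappa_{ik}+j>0$. Then
\[\dim_\FF\Sel(\psi)\equiv\dim_\FF\Sel(1)+r-3\pmod2.\]
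\end{lemma}

\begin{proof}
By \eqref{eq:orth} and Shapiro's lemma, $\calf(\psi)$ and $\calf(1)$ are self-dual Selmer structures on the symplectic module $\mathrm{Ind}\,\Vb$. By the formula of Mazur and Rubin (\cite[Theorem 1.4]{MR}; see \cite{Nek} for general $\FF$), the difference of the Selmer ranks is congruent modulo $2$ to
\[\sum_q\dim\calf_q(\psi)/(\calf_q(\psi)\cap\calf_q(1)),\]
where $q$ runs over the rational primes below $S$. A non-split $q$ contributes nothing, because $\psi$ is trivial there. For $q=v\bar v$ we have $\calf_q=\calf_v\oplus\calf_v^\perp$, so the contribution is congruent to $\dim\calf_v(\psi)-\dim\calf_v(1)$.

Purity gives $H^0(E_v,V_\psi)=0$, and hence
\[\dim\calf_v(\psi)=\dim H^1_f(E_v,V_\psi)+\dim H^0(E_v,\Vb).\]
The first term is $0$ if $v\nmid\ell$ and is $r$ if $v=\frkl$. For $\psi=1$ we have $r=3$.
\end{proof}

\subsection{The tame height pairing}

Fix an everywhere unramified character $\xi$, possibly trivial, whose Galois character takes values in $1+\ell\ZZ_\ell$. Put $\mathscr G=\Gal(E_S/E(\mu_\ell))$. Let $\mathscr G^\circ$ be the set of elements of $\mathscr G$ without the eigenvalue $1$ on $\Vb$. It is stable under $g\mapsto g^c$ by \eqref{eq:pol}. Fix an isomorphism of groups $\mu_\ell\simeq\FF_\ell$.

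Let $p$ be a prime not below $S$ that splits completely in $E(\mu_\ell)$; it need not be ordinary. Choose a prime of $\overline\QQ$ above $p$. Let $\frkp$ be the prime of $E$ below it, $D\subset\Gamma_E$ its decomposition group, and $\varphi\in\mathscr G$ its Frobenius element.

Since $\ell\nmid6h_E$, the group $\frkX_p$ has a unique subgroup of order $\ell$, and its generators are ramified at $p$. Write a generator as $\chi=\zeta^\theta$ with $\theta:\Gamma_E\to\FF_\ell$. Then $\theta(g^c)=-\theta(g)$. We choose the generator for which the first of the identities
\begin{equation}\label{eq:norm}
\inv_\frkp(\theta\cup u)=u(\varphi),\qquad\inv_{\bar\frkp}(\theta\cup u')=u'(\varphi^c)
\end{equation}
holds for all unramified homomorphisms $u:D\to\mu_\ell$. The second then holds for all unramified $u':D^c\to\mu_\ell$, because $c$ acts by $-1$ on both $\theta$ and $\mu_\ell$.

For $v\in S$ let $k_v$ be a Kummer cocycle of a generator of $v^{h_E}$. The reciprocity law for $\theta\cup k_v$ gives
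\[\pm h_E\,\theta(\mathrm{Frob}_v)=k_v(\varphi)+k_v(\varphi^c).\]
So the restrictions of $\chi$ to the places in $S$ are determined by the value at $\varphi$ of the homomorphism
\[\vartheta:\mathscr G\to\FF_\ell^S,\qquad\vartheta(g)=(k_v(g)+k_v(g^c))_{v\in S}.\]
Every value of $\vartheta$ is attained at a Frobenius element.

For each value of $\vartheta$ we make the following choices once and for all. Put $X=\Sel(\xi\chi)$, and identify $X$ with a space of cocycles representing it. For $a,b\in X$ the class of $a\cup b^c$ in $H^2(\Gamma_{E,S},\FF(1))$ is locally trivial by \eqref{eq:orth}. It is zero because $\ell\nmid h_E$. Choose cochains $u_{a,b}$ on $\Gamma_{E,S}$, bilinear in $(a,b)$, with
\begin{equation}\label{eq:du}
du_{a,b}=a\cup b^c.
\end{equation}

We have $\calo'/\varpi^2=\FF[\epsilon]$, and $\Gamma_E$ acts on $T_{\xi\chi}/\varpi^2=\Vb\oplus\epsilon\Vb$ through the twist by $1+\epsilon\theta$. So $a+\epsilon y$ is a cocycle exactly when $dy=-\theta\cup a$. In that case
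\[z(a,y,b)=y\cup b^c-\theta\cup u_{a,b}\]
is a $2$-cocycle with values in $\FF(1)$, by \eqref{eq:du}.

\begin{lemma}\label{lem:local}
Let $v\in S$ and $a,b\in X$. Choose a local cochain $y$ such that $a+\epsilon y$ is a cocycle whose class lifts to $H^1_f(E_v,T_{\xi\chi})$. Then $\beta_v(a,b)=\inv_vz(a,y,b)$ is independent of $y$. It is a bilinear form that depends on $p$ only through $\vartheta(\varphi)$.
\end{lemma}

\begin{proof}
Such a $y$ exists because $a_v\in\calf_v(\xi\chi)$. Two choices differ by a cocycle $y'$ such that $\epsilon y'$ lifts to a class in $H^1_f(E_v,T_{\xi\chi})$. This class vanishes modulo $\varpi$. By saturation it equals $\varpi x$ with $x\in H^1_f(E_v,T_{\xi\chi})$.

Then $y'-(x\bmod\varpi)$ dies in $H^1(E_v,T_{\xi\chi}/\varpi^2)$, so it comes from $H^0(E_v,\Vb)$ under the connecting map. This map factors through the torsion of $H^1(E_v,T_{\xi\chi})$. Hence $y'\in\calf_v(\xi\chi)$, and $\inv_v(y'\cup b^c)=0$ by \eqref{eq:orth}. The remaining assertions follow from the definition.
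\end{proof}

For $g\in\mathscr G^\circ$ define bilinear forms on the space $X$ attached to $\vartheta(g)=\vartheta(g^c)$ by
\[\gamma_g(a,b)=\bigl((g-1)^{-1}a(g),b(g^c)\bigr)-u_{a,b}(g),\qquad
\mathscr B_g=\gamma_g+\gamma_{g^c}+\sum_{v\in S}\beta_v.\]

\begin{proposition}\label{prop:height}
If $\varphi\in\mathscr G^\circ$ and $\mathscr B_\varphi$ is non-degenerate, then $H^1_f(E,V_{\xi\chi})=0$.
\end{proposition}

\begin{proof}
Suppose not. Scale a non-zero Selmer class so that it lies in $H^1(\Gamma_{E,S\cup\{\frkp,\bar\frkp\}},T_{\xi\chi})$ and is not divisible by $\varpi$. Since $\varphi\in\mathscr G^\circ$ and $p\equiv1\pmod\ell$, all cohomology of $\Vb$ over $E_\frkp$ and $E_{\bar\frkp}$ vanishes. So the reduction of the class modulo $\varpi$ is a non-zero element $a\in X$. Represent its reduction modulo $\varpi^2$ by $a+\epsilon y$.

Let $b\in X$. We compute the local invariants of $z=z(a,y,b)$. At $v\in S$ the invariant is $\beta_v(a,b)$. Outside $S\cup\{\frkp,\bar\frkp\}$ it is zero, since $z$ is unramified there.

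On $D$ we have $a=dm$ with $m=(\varphi-1)^{-1}a(\varphi)$. Then $y-\theta\cup m$ is a cocycle on $D$, hence a coboundary. So $z$ is cohomologous on $D$ to
\[\theta\cup(m\cup b^c-u_{a,b}).\]
The second factor is an unramified homomorphism, and \eqref{eq:norm} gives $\inv_\frkp z=\gamma_\varphi(a,b)$. In the same way $\inv_{\bar\frkp}z=\gamma_{\varphi^c}(a,b)$. The invariants add up to zero, so $\mathscr B_\varphi(a,b)=0$ for all $b$. This is a contradiction.
\end{proof}

\subsection{Variation of the pairing}

Put $\mathscr G_1=\Gal(E_S/E_1)$ and let $\mathscr Z$ be the closure of its commutator subgroup. The map $\vartheta$ and the action on $\Vb$ are constant on each coset $\mathscr Zg$ in $\mathscr G$.

\begin{lemma}\label{lem:var}
For $g\in\mathscr G^\circ$ the map $t\mapsto\mathscr B_{tg}-\mathscr B_g$ is a homomorphism from $\mathscr Z$ onto the group of all alternating forms on $X$.
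\end{lemma}

\begin{proof}
The cocycles in $X$ are homomorphisms on $\mathscr G_1$, so they vanish on $\mathscr Z$. By \eqref{eq:du} we have $u_{a,b}(tg')=u_{a,b}(t)+u_{a,b}(g')$ for $t\in\mathscr Z$ and any $g'$. Therefore
\[(\mathscr B_{tg}-\mathscr B_g)(a,b)=-u_{a,b}(t)-u_{a,b}(t^c),\]
which is a homomorphism in $t$. For $g_1,g_2\in\mathscr G_1$ equation \eqref{eq:du} reads
\[u_{a,b}(g_1g_2)=u_{a,b}(g_1)+u_{a,b}(g_2)-(a(g_1),b(g_2^c)).\]
Take $t=g_1g_2g_1^{-1}g_2^{-1}$. Since the pairing is symmetric, we obtain
\[(\mathscr B_{tg}-\mathscr B_g)(a,b)=B(a,b)-B(b,a),\]
where $B(a,b)=(a(g_1),b(g_2^c))-(a(g_2),b(g_1^c))$. So the image consists of alternating forms.

Consider the $\Gamma_E$-equivariant homomorphism
\[\mathscr G_1\to\Hom_\FF(X,\Vb)\oplus\Hom_\FF(X,\Vb^c),\qquad g_1\mapsto(a\mapsto a(g_1),\ a\mapsto a(g_1^c)).\]
By Lemma \ref{lem:image}(3) its image is the sum of its two projections. If one of them were a proper submodule, then some non-zero $a\in X$ would vanish on $\mathscr G_1$. This is excluded by Lemma \ref{lem:image}(2), so the map is onto.

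Let $f_1,f_2$ be linear forms on $X$, and choose $x_1,x_2\in\Vb$ with $(x_1,x_2)=1$. Take $g_1$ and $g_2$ with images $(f_1x_1,0)$ and $(0,f_2x_2)$. Then $B(a,b)=f_1(a)f_2(b)$. The resulting forms $f_1\wedge f_2$ generate the additive group of alternating forms.
\end{proof}

\begin{lemma}\label{lem:linalg}
Let $\mathscr B$ be a bilinear form on a space of even dimension $d$ over a field with $Q$ elements. The proportion of alternating forms $A$ for which $\mathscr B+A$ is degenerate is at most $2/(Q-1)$.
\end{lemma}

\begin{proof}
A vector $x\neq0$ lies in the left kernel of $\mathscr B+A$ with probability $Q^{1-d}$ if $\mathscr B(x,x)=0$, and never otherwise. If the quadratic form $\mathscr B(x,x)$ is not zero, it has at most $2Q^{d-1}$ zeros. A non-zero kernel has at least $Q-1$ non-zero vectors, and the bound follows. If the quadratic form is zero, then $\mathscr B+A$ is alternating and its kernel has even dimension. The proportion is then at most $Q/(Q^2-1)$.
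\end{proof}

\begin{proposition}\label{prop:selmer}
Suppose that $\dim\Sel(\xi)$ is even. For all split primes $p\equiv1\pmod\ell$ outside a set of relative upper density $O(1/\ell)$, there is a character $\chi\in\frkX_p$ of order $\ell$ with $H^1_f(E,V_{\xi\chi})=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:parity} each of the spaces $X$ has even dimension. The set of $g\in\mathscr G^\circ$ for which $\mathscr B_g$ is non-degenerate is open and closed. Apply Lemmas \ref{lem:var} and \ref{lem:linalg} on each coset of $\mathscr Z$ in $\mathscr G^\circ$. Together with Lemma \ref{lem:image}(1), they show that this set has measure $1-O(1/\ell)$ in $\mathscr G$. Now use Chebotarev's theorem and Proposition \ref{prop:height}.
\end{proof}

\section{Central values of tame twists}\label{sec:5}

\subsection{The theorem of Skinner and Urban}

\begin{theorem}[\cite{SU}]\label{thm:SU}
Let $\Sigma'$ be a conjugate self-dual cuspidal representation of $\GL_6$ over $E$ with archimedean parameter $\bigoplus_\kappa(z/\bar z)^\kappa$. Assume that the $\kappa\in\frac12+\ZZ$ are distinct and different from $\pm\frac12$, and that $r$ of them are positive. Assume that $\Sigma'$ is the base change of a holomorphic cuspidal representation of a unitary group of signature $(r,6-r)$. Let $\ell$ be an odd split prime at which $\Sigma'$ is unramified and ordinary. Let $V'$ be the associated $\ell$-adic representation of weight $-1$, and assume that it is residually absolutely irreducible. If $L(\frac12,\Sigma')=0$, then $H^1_f(E,V')\neq0$.
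\end{theorem}

The paper \cite{SU} assumes the existence of Galois representations for unitary groups, which has since been established. We quote its result as restated in \cite[Theorem 1.2]{Wan}. Wan gives a second proof under a local condition that always holds for quasi-split groups \cite[Theorem 1.3]{Wan}.

We shall apply the theorem to twists $\Sigma'$ of $\Sigma$ by admissible characters, with $r=3$ or $r=6$. The characters that we use are trivial at all non-split primes. Two facts are needed.

\emph{Root numbers.} Use an additive character of the ad\`eles of $E$ that is trivial on $E+\A$. Split primes then contribute $1$. By (dist) and the local Gan--Gross--Prasad theorem \cite{BP1}, a non-split prime $q$ contributes $-1$ exactly when $H(\QQ_q)$ is compact. The number of such $q$ is odd because $H(\RR)$ is compact. The real place contributes $(-1)^r$. Hence
\begin{equation}\label{eq:sign}
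\text{the root number of $\Sigma'$ is }(-1)^{r+1}.
\end{equation}

\emph{Descent.} As $\Sigma'$ is cuspidal, every member of its packet on a unitary group in six variables is automorphic \cite{Mok,KMSW}. For $r=3$ we take the quasi-split group. For $r=6$ choose a prime $q$ with $H(\QQ_q)$ compact, and take the definite group that is quasi-split at all primes except $q$. The parameter of $\Sigma'_q$ has root number $-1$, so it is not of the form $R\oplus(R^c)^\vee$ \cite[\S5]{GGP}. It is therefore relevant for the non-quasi-split form, and the packet is not empty.

\subsection{The parity of the residual Selmer group}

\begin{proposition}\label{prop:even}
For every sufficiently large auxiliary prime $\ell$, the dimension of $\Sel(1)$ is even.
\end{proposition}

\begin{proof}
Let $\xi_0$ be an everywhere unramified character of type $w_E$. Let $\xi=\xi_0^m$, where $m$ is a large positive multiple of $h_E(\ell-1)$. The Galois character of $\xi$ takes values in $1+\ell\ZZ_\ell$, and $\kappa_{ik}+mw_E>1$ for all $i,k$.

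Suppose that $\dim\Sel(1)$ is odd. Then $\dim\Sel(\xi)$ is even by Lemma \ref{lem:parity} with $r=6$. Proposition \ref{prop:selmer} gives a character $\chi$ with $H^1_f(E,V_{\xi\chi})=0$. But the twist of $\Sigma$ by $\xi\chi$ has root number $-1$ by \eqref{eq:sign}, so its central value vanishes. This contradicts Theorem \ref{thm:SU}.
\end{proof}

\subsection{Twists of prime conductor}\label{ssec:sieve}

\begin{theorem}\label{thm:tame}
Assume that the set of ordinary primes does not have Dirichlet density zero. Let $M'$ be a positive integer. For all split primes $p$ outside a set of natural density zero, there is a character $\chi\in\frkX_p$ of prime order not dividing $M'$ with $L(\chi)\neq0$.
\end{theorem}

\begin{proof}
The auxiliary primes have positive upper Dirichlet density, so the sum of their reciprocals diverges. Let $\mathcal E$ be the set of split primes for which the assertion fails. Let $\ell>M'$ be a large auxiliary prime. Apply Propositions \ref{prop:even} and \ref{prop:selmer} with $\xi=1$, and Theorem \ref{thm:SU} with $r=3$. They show that the primes $p\in\mathcal E$ with $p\equiv1\pmod\ell$ have upper density $O(\ell^{-2})$.

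Hence for large $Y$ and any $Y'>Y$ the upper density of $\mathcal E$ is at most
\[\prod_{\substack{Y<\ell<Y'\\ \ell\text{ auxiliary}}}\Bigl(1-\frac1{\ell-1}\Bigr)+O\Bigl(\sum_{\ell>Y}\frac1{\ell^2}\Bigr).\]
Let first $Y'$ and then $Y$ tend to infinity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

If the ordinary primes have Dirichlet density zero, there is nothing to prove. Assume that they do not. Put $\xi=1$ if the sum of the exponents is not zero. Otherwise put $\xi=\xi_0^M$, which has type $h_Ew_K$. By (b) the character $\xi$ is critical. The pair $(\pi,\sigma\otimes\xi\circ\det)$ satisfies (cusp), (dist) and (a), and its exponents have non-zero sum.

Apply Theorem \ref{thm:tame} to this pair with $M'=M$. For all ordinary $p$ outside a set of density zero we obtain $\chi\in\frkX_p$ of order prime to $M$ with $L(\xi\chi)\neq0$. The branch of $\xi\chi$ lies in $\wh\Delta^M$ and is not null. By Proposition \ref{prop:branch} no branch in $\wh\Delta^M$ is null. Proposition \ref{prop:rigid} now gives the theorem. \qed

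\subsection{Proof of Corollary \ref{cor:A}}

Let $\mathbf T$ be the ordinary Hecke algebra of $H$ at the tame level of $\boldsymbol g$. Let $\lambda_{\boldsymbol g}:\mathbf T\to\mathbf I_2$ be the eigensystem of $\boldsymbol g$; its kernel is a minimal prime. Twisting by the universal character of $\mathcal C_p/\Delta$ gives a homomorphism from $\mathbf T$ to the domain $\mathbf I_2[[\mathcal C_p/\Delta]]$. Its kernel is a prime contained in $\ker\lambda_{\boldsymbol g}$, so the two kernels agree.

Thus $\sigma\otimes\chi_0\nu\circ\det$ is a specialization of $\boldsymbol g$ for every $\nu\in\frkX_p$ of $p$-power order. By (a) and (dist), this specialization together with $\pi$ lies in the interpolation range of \cite[Theorem 1.1]{HY}. If $\nu$ has large conductor, the modified Euler factor there is a product of epsilon factors. The value of $L_p(\mathbf V)$ is then a non-zero multiple of $L(\chi_0\nu)$, which is non-zero for almost all $\nu$ by Theorem \ref{thm:A}. \qed

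\begin{thebibliography}{99}

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, Ann. of Math. {\bf 179} (2014), 501--609.

\bibitem{BC} J.~Bella\"iche and G.~Chenevier, The sign of Galois representations attached to automorphic forms for unitary groups, Compos. Math. {\bf 147} (2011), 1337--1352.

\bibitem{BP1} R.~Beuzart-Plessis, Endoscopie et conjecture locale raffin\'ee de Gan--Gross--Prasad pour les groupes unitaires, Compos. Math. {\bf 151} (2015), 1309--1371.

\bibitem{BP2} R.~Beuzart-Plessis, A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case, Ast\'erisque {\bf 418} (2020).

\bibitem{BLZZ} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang and X.~Zhu, Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture, Ann. of Math. {\bf 194} (2021), 519--584.

\bibitem{BR} D.~Blasius and J.~Rogawski, Tate classes and arithmetic quotients of the two-ball, in The zeta functions of Picard modular surfaces, Univ. Montr\'eal, 1992, 421--444.

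\bibitem{BK} S.~Bloch and K.~Kato, $L$-functions and Tamagawa numbers of motives, in The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{Car} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. {\bf 161} (2012), 2311--2413.

\bibitem{Car2} A.~Caraiani, Monodromy and local-global compatibility for $l=p$, Algebra Number Theory {\bf 8} (2014), 1597--1646.

\bibitem{Cry} H.~Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, Contemp. Math. {\bf 165} (1994), 213--237.

\bibitem{CH} M.~Chida and M.-L.~Hsieh, Special values of anticyclotomic $L$-functions for modular forms, J. Reine Angew. Math. {\bf 741} (2018), 87--131.

\bibitem{CV} C.~Cornut and V.~Vatsal, Nontriviality of Rankin--Selberg $L$-functions and CM points, in $L$-functions and Galois representations, Cambridge Univ. Press, 2007, 121--186.

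\bibitem{DJR} M.~Dimitrov, F.~Januszewski and A.~Raghuram, $L$-functions of $\GL(2n)$: $p$-adic properties and non-vanishing of twists, arXiv:1802.10064.

\bibitem{GGP} W.~T.~Gan, B.~Gross and D.~Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, Ast\'erisque {\bf 346} (2012), 1--109.

\bibitem{HY} M.-L.~Hsieh and S.~Yamana, Five-variable $p$-adic $L$-functions for $\U(3)\times\U(2)$, arXiv preprint, 2023.

\bibitem{Jan} F.~Januszewski, Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values, arXiv:1708.02616.

\bibitem{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin and P.-J.~White, Endoscopic classification of representations: inner forms of unitary groups, arXiv preprint, 2014.

\bibitem{KS} H.~Kim and F.~Shahidi, Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$, Ann. of Math. {\bf 155} (2002), 837--893.

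\bibitem{LP} M.~Larsen and R.~Pink, Finite subgroups of algebraic groups, J. Amer. Math. Soc. {\bf 24} (2011), 1105--1158.

\bibitem{Liu1} Y.~Liu, Anticyclotomic $p$-adic $L$-functions for Rankin--Selberg product, arXiv:2306.07039.

\bibitem{Liu2} Y.~Liu, Bessel periods and Selmer groups over ordinary Rankin--Selberg eigenvariety, arXiv:2412.18881.

\bibitem{MR} B.~Mazur and K.~Rubin, Finding large Selmer rank via an arithmetic theory of local constants, Ann. of Math. {\bf 166} (2007), 579--612.

\bibitem{MR2} B.~Mazur and K.~Rubin, Diophantine stability, Amer. J. Math. {\bf 140} (2018), 571--616.

\bibitem{MT} B.~Mazur and J.~Tate, Refined conjectures of the ``Birch and Swinnerton-Dyer type'', Duke Math. J. {\bf 54} (1987), 711--750.

\bibitem{Mok} C.~P.~Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. {\bf 235} (2015), no.~1108.

\bibitem{Nek} J.~Nekov\'a\v r, Some consequences of a formula of Mazur and Rubin for arithmetic local constants, Algebra Number Theory {\bf 7} (2013), 1101--1120.

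\bibitem{Rib} K.~Ribet, Galois representations attached to eigenforms with Nebentypus, Lecture Notes in Math. {\bf 601}, Springer, 1977, 17--51.

\bibitem{Roh} D.~Rohrlich, On $L$-functions of elliptic curves and anticyclotomic towers, Invent. Math. {\bf 75} (1984), 383--408.

\bibitem{SU} C.~Skinner and E.~Urban, Vanishing of $L$-functions and ranks of Selmer groups, in International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006, 473--500.

\bibitem{Smi} A.~Smith, Governing fields and statistics for $4$-Selmer groups and $8$-class groups, arXiv preprint, 2016.

\bibitem{Vat} V.~Vatsal, Uniform distribution of Heegner points, Invent. Math. {\bf 148} (2002), 1--46.

\bibitem{Wan} X.~Wan, Iwasawa theory for $\U(r,s)$, Bloch--Kato conjecture and functional equation, arXiv:1908.07205.

\end{thebibliography}
\end{document}
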